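\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\mathbf e}
\newcommand{\q}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bi}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Asaeda-Haagerup series and the $AH+k$ subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Morita class of the $AH+2$ subfactor is the first in an infinite series, by constructing a $3^{\Z_{4n}\times\Z_2}$ subfactor and an orbifold of it for every $n$. We then determine where $AH$, $AH+1$ and $AH+2$ have analogues. With $d_n=4n+\sqrt{16n^2+1}$ and $k\ge0$ an integer, the $n$th class contains an irreducible subfactor of index $\frac{d_n+1}{2}+k$ if and only if $n=1$ and $k\le2$.
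\end{abstract}

\section{Introduction}

The Asaeda-Haagerup subfactor $AH$ has index $(5+\sqrt{17})/2$ \cite{AH}. Its Morita class contains two subfactors whose indices are larger by $1$ and by $2$: Asaeda and Grossman constructed $AH+1$ \cite{AG}, and Grossman constructed $AH+2$ \cite{G}. The class also contains a more symmetric subfactor $2AH$, which Grossman, Izumi and Snyder obtained as an orbifold of a $3^{\Z_4\times\Z_2}$ subfactor \cite{GIS}. The second proof in \cite{G} derives $AH+2$ from $2AH$, $AH$, and a Klein four-group of outer automorphisms of the even part of $2AH$. An extension by this group was later constructed in \cite{GIS2}.

The modular data computed in \cite{GI2} suggested that $2AH$ begins a series indexed by the groups $\Z_{4n}\times\Z_2$. This raises two questions: whether the series exists, and whether the chain $AH$, $AH+1$, $AH+2$ continues along it. We answer both. Put $d_n=4n+\sqrt{16n^2+1}$.

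\begin{main}\label{A}
For every $n\ge1$ there is a subfactor $2AH_n$ of index $1+d_n$ whose principal even part $\D_n$ has simple objects $\alpha_i$ and $\alpha_i\xi$, $i\in\Z_{4n}$, with
\[\alpha_i\alpha_j=\alpha_{i+j},\qquad \alpha_i\xi=\xi\alpha_{-i},\qquad \xi^2=1+2\sum_i\alpha_i\xi .\]
It is an orbifold of a $3^{\Z_{4n}\times\Z_2}$ subfactor, and $\mathrm{Out}(\D_n)$ contains $\Z_2\times\Z_2$. The category $\D_1$ is Morita equivalent to the even parts of $AH$, $AH+1$ and $AH+2$.
\end{main}

\begin{main}\label{B}
Let $n\ge1$ and $k\ge0$ be integers. Some fusion category Morita equivalent to $\D_n$ contains an irreducible Q-system of dimension $\frac{d_n+1}{2}+k$ if and only if $n=1$ and $k\le2$.
\end{main}

The construction applies to other groups as well.

\begin{main}\label{C}
There is a $3^A$ subfactor for every finite cyclic group $A$ and for every $A=\Z_{2j}\times\Z_2$.
\end{main}

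For groups of even order, $3^A$ subfactors have previously been found one group at a time, by solving Izumi's equations \cite{I3,GIS,GI2}. For odd cyclic groups, Huang \cite{H} and Gannon, Schopieray and Yadav \cite{GSY} recently constructed categories with the right fusion rules, leaving unitarity open. Radchenko and Wheeler \cite{RW} constructed non-unitary near-group categories from finite quantum dilogarithms, and their equations are our starting point. We pass from a near-group category to a Haagerup-type category by Izumi's twisted de-equivariantization \cite{I2}. The main new points are that a unit of norm $-1$ forces the Q-system equations to hold, and the analysis of module categories behind Theorem \ref{B}. The latter is in the spirit of \cite{GS} and of the classification of algebras for odd groups in \cite{GSY}.

We also need a Galois conjugate of the dilogarithm to be unimodular. According to \cite{V}, a subsequent preprint of Radchenko and Wheeler \cite{RW2} proves the full reciprocity law for Stark units, which should contain this fact. We have not been able to consult that preprint, so we give an independent proof of the case we need. We claim no priority for it, nor for the odd order case of Theorem \ref{C}.

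For $n=1$ we recover all three inputs of the second proof in \cite{G}, without solving any equations numerically. The final passage from these inputs to $AH+1$ and $AH+2$ is quoted from \cite{G}. For $n=1$, the ``only if'' part of Theorem \ref{B} can also be extracted from the computer-assisted classification in \cite{GS,GIS}. We do not determine whether the list in Theorem \ref{C} is complete.

Section 2 collects background. Section 3 proves Theorem \ref{C}. Section 4 constructs the series and studies its module categories. Section 5 completes the proofs of Theorems \ref{A} and \ref{B}. Appendix A treats Galois conjugation.

\section{Preliminaries}

\subsection{Subfactors and tensor categories}

We use sector notation. The symbol $(\sigma,\tau)$ denotes an intertwiner space or its dimension, and in the second sense it is extended to an inner product on real Grothendieck groups. If $\mu$ is a simple object of a module category, then $\mu\bar\mu$ is its internal endomorphism algebra and $d(\mu)^2=d(\mu\bar\mu)$. We use the following standard facts; see \cite{GS,GIS}.

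\begin{itemize}
\item[(F1)] We have $\mu\bar\mu\cong\nu\bar\nu$ as algebras if and only if $\nu\cong\mu\gamma$, under an equivalence of module categories, for an invertible object $\gamma$ of the dual category.
\item[(F2)] If $B$ is the group of invertible objects fixing $\mu$, then $R_B=\bigoplus_{\gamma\in B}\gamma$ is a subalgebra of $\mu\bar\mu$. As an $R_B$-module, $\mu$ is a simple object $\tilde\mu$ of a module category over the $R_B$-bimodules, and $d(\tilde\mu)^2=d(\mu)^2/|B|$.
\item[(F3)] The sum of $d(\mu)^2$ over the simple objects of an invertible bimodule category is the global dimension.
\end{itemize}

\begin{lemma}[\cite{GI1}; see {\cite[Section 2.2]{GIS}}]\label{crit}
Let $\xi\ne1$ be simple and self-dual of dimension $d$, and let $R\in(1,\xi^2)$ be an isometry. Q-systems for $1+\xi$ correspond to isometries $S\in(\xi,\xi^2)$, up to sign, satisfying
\[\xi(S)R=SR,\qquad \sqrt d\,R+(d-1)S^2=\sqrt d\,\xi(R)+(d-1)\xi(S)S .\]
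\end{lemma}

\begin{theorem}[{\cite[Theorem 3.4]{GS}}]\label{recog}
If $\sigma$ is a self-dual simple object of a unitary fusion category and $\sigma^2=1+\sigma+Y$ with $Y$ simple and not invertible, then $1+\sigma$ admits a Q-system.
\end{theorem}

\subsection{Near-group categories}

Let $G$ be an abelian group of order $N$ with a nondegenerate symmetric bicharacter $\bi\cdot\cdot$, and let $D=(N+\sqrt{N^2+4N})/2$. Consider functions $a:G\to\mathbb T$ and $b:G\to\mathbb C$ satisfying
\begin{equation}\label{izumi}
\begin{gathered}
a(-g)=a(g),\qquad a(g+h)\bi gh=a(g)a(h),\qquad \textstyle\sum_g a(g)=\sqrt N,\\
b(0)=-1/D,\qquad \overline{b(g)}=a(g)b(-g),\qquad \textstyle\sum_g\overline{\bi hg}\,b(g)=\sqrt N\,\overline{b(h)},\\
\textstyle\sum_g b(g+h)\overline{b(g)}=\delta_{h,0}-1/D,\\
\textstyle\sum_g b(g+h)b(g+k)\overline{b(g)}=\overline{\bi hk}\,b(h)b(k)-1/(D\sqrt N).
\end{gathered}
\end{equation}
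These are Izumi's equations with his constant $c$ equal to $1$.

\begin{theorem}[{\cite[Section 5]{I1}}; see also \cite{EG,I2}]\label{ng}
A solution of \eqref{izumi} gives a type III factor $M$ containing Cuntz generators $S_g,T_g$ ($g\in G$), an outer action $\alpha$ of $G$, and an irreducible endomorphism $\rho$ of dimension $D$, such that
\begin{equation}\label{rel}
\begin{gathered}
\alpha_g\rho=\rho,\qquad \rho\alpha_g=\Ad U(g)\circ\rho,\\
\textstyle\rho^2(x)=\sum_gS_g\alpha_g(x)S_g^*+\sum_gT_g\rho(x)T_g^* .
\end{gathered}
\end{equation}
Here $U(g)=\sum_h\bi gh S_hS_h^*+\sum_hT_{h-g}T_h^*$, $\alpha_g(S_h)=S_{g+h}$, $\alpha_g(T_h)=\bi ghT_h$, and
\begin{align*}
\rho(S_0)&=\frac1D\sum_hS_h+\frac1{\sqrt D}\sum_ha(h)T_hT_{-h},\\
\rho(T_g)&=\frac1{\sqrt{ND}}\sum_{h,k}\bi k{g-h}S_hT_k^*
+\frac{\overline{a(g)}}{\sqrt N}\sum_{h,k}\bi h{g+k}T_hS_kS_k^*\\
&\qquad+\sum_{h,k}a(h)b(h+g)\bi kgT_{h+k}T_{-h}T_k^* .
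\end{align*}
\end{theorem}

We have $\alpha_h(U(g))=\overline{\bi gh}U(g)$ and
\[\rho(U(g))=\sum_hS_hS_{h+g}^*+\sum_h\overline{a(g)\bi gh}\,T_hU(g)T_{h-g}^* .\]
Indeed, substitution shows that left multiplication by the right side sends $\rho(S_h)$ to $\bi gh\rho(S_h)$ and $\rho(T_h)$ to $\rho(T_{h-g})$. Put $u_g=a(g)U(g)$. Since $a(g)^2\bi gg=1$, we obtain
\begin{equation}\label{half}
\rho(u_g)u_g\alpha_g(S_h)=\bi ghS_h,\qquad \rho(u_g)u_g\alpha_g(T_h)=T_hu_g .
\end{equation}

\subsection{Finite quantum dilogarithms}

Write $\e(x)=e^{2\pi ix}$. Let $K\subset\mathbb R$ be a real quadratic field with conjugation $x\mapsto x'$. Let $L\subset K$ be a lattice, and let $\eps>1$ be a totally positive unit with $\eps L=L$. The group $G=L/(\eps-1)L$ has order $N=\eps+\eps^{-1}-2$.

Choose a basis $w_1,w_2$ of $L$ with $w_2$ totally positive and $\tau=w_1/w_2>\tau'$. Let $\omega$ be the determinant form in this basis. Let $\gamma\in SL_2(\Z)$ be the matrix with $\gamma(\tau,1)^T=\eps(\tau,1)^T$; its lower left entry is positive. Let $\mu_\gamma$ be its Dedekind eta multiplier, a root of unity. For $u=u_1w_1+u_2w_2$ put
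\[\q(u)=(-1)^{u_1+u_2+u_1u_2}\,\e\Big(\frac{\omega(\eps u,u)}{2N}\Big),\qquad \q(u,v)=\e\Big(\frac{\omega(\eps u-u,v)}N\Big).\]
These descend to $G$, and $\q(u+v)=\q(u)\q(v)\q(u,v)$. For $u\neq0$ in $G$, write $u/(1-\eps)=r_1w_1+r_2w_2$ and set
\[\varpi(\zeta)=\prod_{j\ge0}\big(1-\e((r_1+j)\zeta+r_2)\big),\qquad E(u)=\mu_\gamma\lim_{\zeta\to\tau}\frac{\varpi(\zeta)}{\varpi(\gamma\zeta)},\]
with $\zeta$ in the upper half plane. Put $E(0)=\sqrt\eps$ and $E^*(u)=\q(u)E(-u)$. In the notation of \cite{RW}, $E=F_\gamma^+$ and $E^*=1/F_\gamma^-$.

\begin{theorem}[{\cite[Theorems 1 and 2 and the cubic equation after them]{RW}}]
The values of $E$ are algebraic, $E(u)E^*(u)=1$ for $u\ne0$, and
\begin{align}
\textstyle N^{-1/2}\sum_x\q(x,u)E(x)&=\mu_\gamma E^*(u),\label{four}\\
\textstyle N^{-1/2}\sum_x\q(x,u)E(x)E^*(x+v)&=E(u+v)E^*(u)E^*(v),\label{pent}\\
\textstyle N^{-1/2}\sum_xE(x+u)E(x+v)E^*(x)&=\q(u,v)E(u)E(v)-C.\label{cub}
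\end{align}
Here \eqref{pent} is for $(u,v)\ne(0,0)$, and $C$ is a constant.
\end{theorem}

Taking $v=0$ in \eqref{cub} gives $C=-\mu_\gamma\sqrt\eps$.

Put $X(u)=E(u)/E(-u)$. By \cite[Corollary 1.2]{K} we have $X(u)>0$, so $X(u)=|E(u)|^2$ for $u\ne0$. (By the Jacobi triple product, the root of unity in that corollary is the inverse of the product of the cocycle values at $u$ and $-u$. The corollary treats the least admissible $\eps$, and powers follow from the cocycle relation.)

The next lemma records well-known properties of Stark--Shintani invariants, in the form we need.

\begin{lemma}\label{s}
There are real numbers $s_L(x)$, for lattices $L\subset K$ and $x\in K\setminus L$, which depend only on $x+L$, such that $X(u)=\eps^{s_L(x)}$ for $x=u/(1-\eps)$ and every $\eps$ as above. They satisfy:
\begin{enumerate}
\item $s_L(-x)=-s_L(x)$;
\item $s_L(x)=\sum_{y\in L/L_1}s_{L_1}(x+y)$ for each sublattice $L_1\subset L$;
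\item $s_{\lambda L}(\lambda x)=\operatorname{sgn}(\lambda')s_L(x)$ for $0<\lambda\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_t=y-ity'$. For a primitive vector $w>0$ of $L$ and $t>0$, let
\[f(t)=\sum\log|1-\e(y_t/w_t)|,\]
summed over those $y\in(x+L)/\Z w$ with $\operatorname{Im}(y_t/w_t)>0$.

Take $w=w_2$ and $\zeta(t)=(w_1)_t/(w_2)_t$. Then $\gamma\zeta(t)=\zeta(t/\eps^2)$, and $f(t)$ differs from $\log|\varpi(\zeta(t))|$ by finitely many terms, each convergent as $t\to0$. Hence $f(t)-f(t/\eps^2)\to\log|E(u)|$. So the limit $s_L(x)=4\lim_{t\to0}f(t)/\log t$ exists, and $\eps^{s_L(x)}=|E(u)|^2$. This gives (1).

Replacing $w$ by another positive primitive vector changes $f$ by a function bounded near $0$. Indeed, the ratio of the two products is Faddeev's modular dilogarithm $\Phi(z;\zeta)$ for the change of basis. This function continues meromorphically across the real points where the automorphy factor is positive, with zeros and poles only at $z\in\Z+\Z\zeta$ \cite[Section 2.2]{RW}.

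For (2), use a primitive $w\in L$ and the multiple $lw$ which is primitive in $L_1$, and apply $\prod_{j=0}^{l-1}(1-\e((z+j)/l))=1-\e(z)$. For (3), use $(\lambda y)_t=\lambda y_{t\lambda'/\lambda}$. If $\lambda'<0$, also use $y_{-t}=\overline{y_t}$ and $|1-\e(\bar z)|=|1-\e(-z)|$, which replace $x$ by $-x$.
\end{proof}

\section{The $3^A$ subfactors}

Fix $m\ge1$, the unit $d=(m+\sqrt{m^2+4})/2$ of norm $-1$, and a lattice $L\subset\Q(d)$ with $dL=L$. Take $\eps=d^2$. Since $\eps-1=md$, we have
\[N=m^2,\qquad D=md,\qquad G=L/mL,\qquad \q(u,v)=\e(\omega(du,v)/m).\]
The element $d+1$ has norm $m$, and $(d-1)(d+1)=md$. So $H=(d+1)L/mL$ is a subgroup of order $m$, fixed pointwise by $d$.

\subsection{A unitary solution}

\begin{lemma}\label{sol}
There is a solution of \eqref{izumi} on $G$, with $\bi\cdot\cdot$ a Galois conjugate of $\q(\cdot,\cdot)^{-1}$, such that $H^\perp=H$, $a=1$ on $H$, and $b=1/m$ on $H\setminus\{0\}$.
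\end{lemma}

\begin{proof}
We have $\omega(\lambda u,\lambda v)=\lambda\lambda'\omega(u,v)$. So $\q(\cdot,\cdot)$ is trivial on $H\times H$, and $H^\perp=H$ by counting. For $u=(d+1)u_0$ we get
\[\q(u)=(-1)^{u_1+u_2+u_1u_2}(-1)^{\omega(du_0,u_0)}.\]
Each factor is $1$ exactly when $du_0\equiv u_0\pmod{2L}$. Thus $\q=1$ on $H$, and summing over cosets of $H$ gives $\sum_G\q=m$.

Let $0\ne h\in H$. Since $dh=h$ and $d'<0$, Lemma \ref{s}(3) gives $X(h)=1$. So $E(h)=E(-h)=\pm1$, and $E^*=E$ on $H$. Put $c(h)=\sum_{x\in H}E(x)E(x+h)$. Summing \eqref{pent} over $u\in H$ with $v=h$ gives $c(h)=E(h)c(h)$. But $c(h)\in2dE(h)+\Z$ is irrational, so $E(h)=1$. Summing \eqref{four} over $H$ now gives $\mu_\gamma=1$.

Choose an automorphism $\sigma$ of $\overline\Q$ with $\sigma(d)=-1/d$, and put
\[a=\sigma\q,\qquad \bi uv=\sigma\q(u,v)^{-1},\qquad b=\sigma E/m .\]
Then $b(0)=-1/D$. By Theorem \ref{unit}, $|b(g)|=1/m$ for $g\ne0$. Therefore $\overline{b(g)}=a(g)b(-g)=\sigma E^*(g)/m$ for all $g$. The Fourier and cubic equations in \eqref{izumi} are the conjugates of \eqref{four} and \eqref{cub}. The quadratic equation follows from the Fourier equation by Plancherel's formula, since $1/D^2-1/N=-1/D$.
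\end{proof}

\subsection{The construction}

Apply Theorem \ref{ng} to this solution. Let $B\supset H$ be a subgroup with $\bi xx=1$ for all $x\in B$. Choose a $2$-cocycle on $B$ whose commutator is $\bi\cdot\cdot$ and which is trivial on $H\times H$. Let $P_B$ be the corresponding twisted crossed product of $M$. It is a factor containing $P_H$, generated by $M$ and unitaries $\lambda_x$ ($x\in B$) which implement $\alpha_x$ and satisfy $\lambda_x\lambda_y=\bi xy\lambda_y\lambda_x$. Following \cite{I2}, we extend $\alpha$ and $\rho$ by
\[\alpha_g(\lambda_x)=\bi gx\lambda_x,\qquad \rho(\lambda_x)=u_x\lambda_x .\]
The second formula defines an endomorphism because $u_x\alpha_x(u_y)=u_{x+y}$ and $\rho\alpha_x=\Ad u_x\circ\rho$ on $M$. The relations \eqref{rel} remain true on $P_B$. The first two are immediate on $\lambda_x$, and the third is \eqref{half}.

Expanding intertwiners in the $\lambda_x$ shows that $\alpha_g$ is inner exactly when $g\in B$, and that $(\rho,\rho)$ is spanned by the $\lambda_x$. For $\chi\in\hat H$ let
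\[p_\chi=\frac1m\sum_{h\in H}\overline{\chi(h)}\lambda_h,\]
and let $\xi_\chi$ be the summand of $\rho$ cut out by $p_\chi$. Write $p=p_1$, $\xi=\xi_1$, and $\chi_g=\bi g\cdot$. Put
\[T=m^{-1/2}\sum_{h\in H}T_h,\qquad R=\sqrt m\,pS_0,\qquad S=Tp .\]

\begin{lemma}\label{fus}
The objects $\alpha_g\xi$, $g\in G/B$, are distinct and simple of dimension $d$, and
\[\alpha_g\xi=\xi\alpha_{-g},\qquad \xi^2=1+\sum_{g\in G/H}\alpha_g\xi .\]
Moreover $R\in(1,\xi^2)$ and $S\in(\xi,\xi^2)$ are isometries.
\end{lemma}

\begin{proof}
We have $\alpha_g(p_\chi)=p_{\chi\bar\chi_g}$ and $U(g)^*p_\chi U(g)=p_{\chi\chi_g}$, and $g\mapsto\chi_g$ identifies $G/H$ with $\hat H$. Since $\lambda_xp_\chi\lambda_x^*=\alpha_x(p_\chi)$, the $p_\chi$ are minimal in $(\rho,\rho)$, and two of them are equivalent exactly when they are conjugate by some $\lambda_x$. This proves everything up to the formula for $\xi^2$, for which it suffices to take $B=H$.

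The identity of $\xi^2$ is $p\rho(p)=p\cdot\frac1m\sum_{h\in H}U(h)$. By \eqref{rel}, $(\xi_\chi,\xi^2)$ is spanned by the elements
\[p\rho(p)T_gp_\chi=\frac1m\,p\sum_{h\in H}T_{g+h}\,p_\chi .\]
Such an element depends only on $g+H$, and it is nonzero exactly when $\chi_g\chi=1$ on $H$. So each $\xi_\chi$ occurs once in $\xi^2$, and $S$ is the isometry for $\chi=1$. Finally $R^*R=1$ and $p\rho(p)R=R$, so $1$ occurs in $\xi^2$. Since $d^2=1+md$, there are no other summands.
\end{proof}

\subsection{Verifying the Q-system relations}

\begin{theorem}\label{Q}
The isometries $R$ and $S$ define a Q-system for $1+\xi$.
\end{theorem}

\begin{proof}
For $h\in H$ we have $\lambda_hT=T\lambda_h$ and $U(h)T=T$. Hence $pT=Tp=\rho(p)T$. Also $pR=\rho(p)R=R$, and $p$ commutes with the image of $\rho$. In each of the following four endomorphisms of $\xi$, these identities move all the projections to the outside. The formulas of Theorem \ref{ng} and Lemma \ref{sol} then give the scalars
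\begin{align*}
R^*\xi(R)&=m\,S_0^*\rho(S_0)=m/D=1/d,\\
R^*\xi(S)S&=\sqrt m\,S_0^*\rho(T)T=\sqrt{m/D}=1/\sqrt d,\\
S^*S^*\xi(R)&=\sqrt m\,T^*T^*\rho(S_0)=\sqrt{m/D}=1/\sqrt d,\\
S^*S^*\xi(S)S&=T^*T^*\rho(T)T=\sum_{h\in H}b(h)=\frac{m-1}m-\frac1{md}=\frac{d-2}{d-1}.
\end{align*}

By Frobenius reciprocity, $\sqrt d\,S^*\xi(R)$ and $\sqrt d\,\xi(S^*)R$ are isometries in $(\xi,\xi^2)$. Each has inner product $1$ with $S$, so both equal $S$. Hence
\[\xi(S)R=\sqrt d\,\xi(S^*)\xi^2(R)R=\sqrt d\,\xi(S^*)RR=SR .\]
The two sides of the second equation in Lemma \ref{crit} both have squared norm $d+(d-1)^2=d^2-d+1$. Their inner product is
\[1+2(d-1)+(d-1)(d-2)=d^2-d+1,\]
so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $B=H$ and $A=G/H=L/(d+1)L$, and write $\iota\bar\iota=1+\xi$. For $g,h\in A$ we have
\[(\alpha_g\iota,\alpha_h\iota)=(\alpha_g\xi\iota,\alpha_h\iota)=\delta_{g,h},\qquad(\alpha_g\xi\iota,\alpha_h\xi\iota)=\delta_{g,h}+1 .\]
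So $\alpha_g\xi\iota=\alpha_g\iota+\kappa$ for a single simple object $\kappa$, and the principal graph is $3^A$.

For $L=\Z[d]$ we get $A=\Z_m$. If $m=4j$, then $\theta=(d+1)/2$ satisfies $\theta^2-(2j+1)\theta+j=0$, and we may take $L=\Z[\theta]$. Then $L/\theta L\cong\Z_j$, so $A=L/2\theta L\cong\Z_{2j}\times\Z_2$.
\end{proof}

\section{The Asaeda-Haagerup series}

From now on $m=8n$, $d=d_n$, $\theta=(d+1)/2$ and $L=\Z[\theta]$. Thus $\theta^2=(4n+1)\theta-2n$, $H=2\theta L/mL$, and $G/H\cong\Z_{4n}\times\Z_2$.

\subsection{The orbifold}

For $u,v\in L$ we have $\q(\theta u,\theta v)=\e(\omega(du,v)/4)$. Put $z=\theta^2$ and $g_0=\theta(\theta-1)$. Both have order two modulo $H$. Now $\omega(d\theta,\theta)=\pm4n$, while $\omega(d(\theta-1),\theta)$ is odd. Therefore
\begin{equation}\label{z}
\bi zz=1,\qquad \bi{g_0}z^2=-1 .
\end{equation}
It follows that $\tilde H=H\cup(z+H)$ is an admissible choice of $B$. The group $G/\tilde H$ has order $4n$. In it $2\theta=\theta^2=0$, so $\theta=2n$. Hence $G/\tilde H\cong\Z_{4n}$ is generated by $1$, and $g_0$ maps to $2n$.

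Let $\D_n$ be the category generated by $\xi$ on $P_{\tilde H}$. Lemma \ref{fus} gives the fusion rules in Theorem \ref{A}, and Theorem \ref{Q} gives the subfactor $2AH_n$. It is obtained from the $3^{\Z_{4n}\times\Z_2}$ subfactor over $P_H$ by adjoining a unitary implementing $\alpha_z$, which is the orbifold construction.

\subsection{Outer automorphisms}

For a character $\psi$ of $\tilde H$, let $\beta_\psi$ be the automorphism of $P_{\tilde H}$ which fixes $M$ and sends $\lambda_x$ to $\psi(x)\lambda_x$. It commutes with $\rho$ and $\alpha$, so it acts on $\D_n$. It sends $p_\chi$ to $p_{\chi\bar\psi}$.

\begin{lemma}\label{inner}
Conjugation by $\alpha_g$ is isomorphic, as a tensor functor on $\D_n$, to $\beta_{\chi_g^2}$.
\end{lemma}

\begin{proof}
Let $\nu=\alpha_g\beta_{\chi_g}^{-2}$. It equals $\alpha_g$ on $M$, and $\nu(\lambda_x)=\overline{\bi gx}\lambda_x$. Put $c(\rho)=u_g\in(\nu\rho,\rho\nu)$ and $c(\alpha_h)=\bi gh\in(\nu\alpha_h,\alpha_h\nu)$. Extend $c$ to words by $c(\sigma\tau)=\sigma(c(\tau))c(\sigma)$; this respects $\alpha_h\rho=\rho$.

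We check that $c(\tau)\nu(t)=t\,c(\sigma)$ for all $t\in(\sigma,\tau)$. This is immediate for $\lambda_x\in(1,\alpha_x)$ and $U(h)\in(\rho,\rho\alpha_h)$, and it is \eqref{half} for $S_h$ and $T_h$. These unitaries and isometries, with their adjoints, generate all intertwiners. So conjugation by $\nu$ is isomorphic to the identity.
\end{proof}

\begin{lemma}\label{out}\leavevmode
\begin{enumerate}
\item The object $1+\xi$ of $\D_n$ admits two inequivalent Q-systems.
\item Conjugation by $\alpha_{2n}$ preserves the Q-system $(R,S)$ up to equivalence, and acts with trace zero on each space $(\alpha_i\xi,\xi^2)$.
\item The $\beta_\psi$ generate a copy of $\Z_2\times\Z_2$ in $\mathrm{Out}(\D_n)$.
\end{enumerate}
\end{lemma}

The action in (2) is only defined up to a scalar, which does not affect the claim.

\begin{proof}
Applying the $\beta_\psi$ to $(R,S)$ gives a Q-system $Q_\chi$ for each $1+\xi_\chi$, defined by elements of $P_H$. Grade $P_{\tilde H}=P_H\oplus P_H\lambda_z$ by $\Z_2$. The equivalence $\xi_{\chi_z}\cong\xi$ is odd, so it carries the vertex of $Q_{\chi_z}$ to an odd isometry in $(\xi,\xi^2)$. This is not proportional to the even isometry $S$. That proves (1), and shows that the $8n$ Q-systems $Q_\chi$ are pairwise inequivalent.

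By \eqref{z} and Lemma \ref{inner}, conjugation by $\alpha_{2n}$ is the grading automorphism. It fixes $R$ and $S$. Each space $(\alpha_i\xi,\xi^2)$ has one even and one odd basis vector. This proves (2).

Every $\psi$ is the restriction of some $\chi_g$, and $G$ has two generators. By Lemma \ref{inner}, the image of the $\beta_\psi$ in $\mathrm{Out}(\D_n)$ is therefore a quotient of $\Z_2\times\Z_2$. The $\beta_\psi$ act on $\{Q_\chi\}$ by all translations of $\hat H$, while inner automorphisms act by translations in $2\hat H$. Since $\hat H/2\hat H\cong\Z_2\times\Z_2$, (3) follows.
\end{proof}

\subsection{Module categories}

Say that a fusion category $\F$ has \emph{type $n$} if the following hold. Its simple objects form a group $\Gamma$ of $4n$ invertible objects and a set $\mathcal X$ of $4n$ objects of dimension $d$. The product of any two members of $\mathcal X$ is one invertible object plus $2\sum_{X\in\mathcal X}X$.

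In this case $\Gamma$ acts simply transitively on $\mathcal X$ from either side. The category $\D_n$ has type $n$.

\begin{lemma}\label{dual}
If $B\subset\Z_{4n}$ is a subgroup and $R_B$ is an algebra in $\D_n$ as in {\rm(F2)}, then the category of $R_B$-bimodules has type $n$.
\end{lemma}

\begin{proof}
Each $B\times B$-orbit of simple objects of $\D_n$ has size $|B|$ and stabilizer isomorphic to $B$. Since $B$ is cyclic, the orbit supports $|B|$ simple bimodules, each free of rank one on the left. This gives $4n$ invertible bimodules and $4n$ of dimension $d$.

Let $X,Y,Z$ be of the second kind, free on $\alpha_i\xi$, $\alpha_j\xi$ and $\alpha_l\xi$. The left module maps $Z\to X\otimes_{R_B}Y$ form the space
\[W=\bigoplus_{h\in B}(\alpha_l\xi,\ \alpha_h\alpha_i\xi\alpha_j\xi),\qquad \dim W=2|B| .\]
The right module structures make $W$ a representation of $B$, whose invariant vectors are the bimodule maps. An element $h'\in B$ shifts the index $h$ by $2h'$, so it has trace zero unless $2h'=0$. If $2n\in B$, it acts on each summand by a scalar multiple of conjugation by $\alpha_{2n}$, and so has trace zero by Lemma \ref{out}(2). Thus $W$ is twice the regular representation, and $Z$ occurs twice in $X\otimes_{R_B}Y$. What remains of this product has dimension $d^2-8nd=1$.
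\end{proof}

Let $\M$ be an indecomposable module category over a category $\F$ of type $n$. In the real Grothendieck group of $\M$, let $V$ be the space of $\Gamma$-invariant vectors. It has an orthonormal basis of normalized orbit sums, and $V^\perp$ is the kernel of $\sum_{\gamma\in\Gamma}\gamma$. The fusion rules show that
\begin{equation}\label{iso}
\text{every simple object of $\F$ acts isometrically on $V^\perp$.}
\end{equation}

On $V$, all members of $\mathcal X$ act by the same symmetric nonnegative irreducible matrix $\Xi$, and $\Xi^2=1+8n\Xi$. The Perron--Frobenius eigenvalue $d$ is simple. Since $\Xi$ is similar to an integer matrix, the conjugate eigenvalue $-1/d$ is simple too. Hence $\Gamma$ has \emph{exactly two orbits}, and
\[\Xi=\begin{pmatrix}a&\sqrt{1+a(8n-a)}\\ \sqrt{1+a(8n-a)}&8n-a\end{pmatrix},\qquad 0\le a\le8n .\]
Here the integer $a$ counts the summands of $X\mu$ lying in the orbit of $\mu$, for $\mu$ in the first orbit and $X\in\mathcal X$. If $\mu$ has stabilizer $B$, then $d(\mu)^2=|B|(1+ad)$.

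\begin{lemma}\label{a}
For a module category over $\D_n$, we have $a\equiv0$ or $\pm1\pmod{4n}$.
\end{lemma}

\begin{proof}
By (F2) and Lemma \ref{dual}, we may pass to a category of type $n$ and an object $\mu$ with $d(\mu)^2=1+ad$. As $d$ is irrational, this object has trivial stabilizer and the same value of $a$.

The vector $y=\mu-\frac1{4n}\sum_\gamma\gamma\mu$ lies in $V^\perp$. Fix $X\in\mathcal X$ and put $c_\gamma=(X\mu,\gamma\mu)$. These are integers with sum $a$. By \eqref{iso},
\[\sum_\gamma\Big(c_\gamma-\frac a{4n}\Big)^2=\sum_\gamma(Xy,\gamma\mu)^2\le\|y\|^2=1-\frac1{4n}.\]
If $a\equiv j\pmod{4n}$ with $0\le j<4n$, then the left side is at least $j(4n-j)/4n$. So $j\in\{0,1,4n-1\}$.
\end{proof}

\begin{lemma}\label{iota}
Let $\F$ have type $n$, and let $\iota\bar\iota=1+\xi$ with $\xi\in\mathcal X$. The simple objects of the module category are the $4n$ objects $\gamma\iota$ and two objects $\kappa_1,\kappa_2$, which $\Gamma$ permutes transitively. We have
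\[\gamma\xi\iota=\gamma\iota+\kappa_1+\kappa_2,\qquad d(\kappa_j)=(\theta-1)\,d(\iota).\]
\end{lemma}

\begin{proof}
Frobenius reciprocity gives $(\gamma\iota,\gamma'\iota)=(\gamma\xi\iota,\gamma'\iota)=\delta_{\gamma,\gamma'}$ and $(\gamma\xi\iota,\gamma'\xi\iota)=\delta_{\gamma,\gamma'}+2$. This yields the decomposition and the list of simple objects. Then $\kappa_j\bar\iota=\sum_{X\in\mathcal X}X$ has dimension $4nd=(\theta-1)(d+1)$. Transitivity holds because there are only two orbits.
\end{proof}

\section{$AH$, $AH+1$ and $AH+2$ within the series}

\subsection{The first member}

\begin{theorem}\label{first}
The dual even part $\D_1'$ of $2AH_1$ is an even part of the Asaeda-Haagerup subfactor.
\end{theorem}

\begin{proof}
We find the simple objects of $\D_1'$ and then apply Theorem \ref{recog}. Let $\iota\bar\iota$ be the Q-system $(R,S)$, and let $v=\kappa_1-\kappa_2\in V^\perp$. The vector $\xi v$ is orthogonal to each $\alpha_i\iota$ and has dimension zero. So $\xi v=\pm v$ by \eqref{iso}.

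To fix the sign, let $\iota'\bar\iota'$ be the second Q-system of Lemma \ref{out}(1). The object $\bar\iota'\iota$ has two simple summands $\sigma_1,\sigma_2$, and neither is invertible, by (F1). Each $\iota'\sigma_j$ properly contains $\iota$, and their sum is $2\iota+\kappa_1+\kappa_2$. So we may assume $\iota'\sigma_j=\iota+\kappa_j$. Then $(\bar\iota'v,\sigma_1)=1$, and hence $(v,(1+\xi)v)=\|\bar\iota'v\|^2>0$. Thus $\xi v=v$. Combining this with $\xi(\kappa_1+\kappa_2)=\xi^2\iota-\xi\iota$ gives
\[\xi\kappa_1=\sum_i\alpha_i\iota+4\kappa_1+3\kappa_2 ,\]
and the same with $\kappa_1$ and $\kappa_2$ exchanged.

Write $\bar\iota\iota=1+\pi$. By Lemma \ref{out}(2) and (F1), $\alpha_2\iota=\iota\alpha$ for an invertible object $\alpha$, so $\bar\iota\alpha_2\iota=\alpha+\pi\alpha$. Since
\[(\bar\iota\alpha_i\iota,\bar\iota\alpha_j\iota)=\delta_{i,j}+\delta_{i,-j},\]
the object $\eta=\bar\iota\alpha_1\iota=\bar\iota\alpha_3\iota$ is simple, and $1,\alpha,\pi,\pi\alpha,\eta$ are distinct. Each $\bar\iota\kappa_j$ contains $\pi$, $\pi\alpha$ and $\eta$ once. The remainders $\mu_j$ satisfy
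\[(\mu_j,\mu_l)=(\kappa_j,(1+\xi)\kappa_l)-3=2\delta_{j,l}.\]
So $\D_1'$ has exactly four more simple objects, which we call \emph{small}. A small object $\rho$ has $\iota\rho=\kappa_1$ or $\kappa_2$, and so has dimension $(d-1)/2$.

No small object is fixed by $\alpha$ on either side. Otherwise (F2) would make $(d-1)^2/8=(3d+1)/4$ an algebraic integer, whereas its trace is $13/2$. So a product of two small objects has at most one invertible summand. Such a product has dimension $(3d+1)/2$. Comparing coefficients of $1$ and $d$ shows that it has one of the forms
\[\text{invertible}+\text{small}+(\text{simple of dimension }d),\qquad\text{small}+\eta .\]

The small summand of $\rho_0\bar\rho_0$ is self-dual, for any small $\rho_0$. So there is a self-dual small object $\rho$, and $\rho^2=1+\sigma+Y$ with $\sigma$ small and self-dual and $Y$ simple of dimension $d$.

If $\sigma\in\{\rho,\alpha\rho\}$, then $\sigma^2=\bar\sigma\sigma=\rho^2=1+\sigma+Y$. Otherwise the small objects are $\rho,\alpha\rho,\sigma,\alpha\sigma$. In that case $\rho\sigma$ contains $\rho$ and has no invertible summand, so $\rho\sigma=\rho+\eta$. Then $(\sigma^2,\rho)=(\sigma,\rho\sigma)=0$ and $(\sigma^2,\alpha\rho)=(\sigma,\alpha\rho\sigma)=0$. So the small summand of $\sigma^2$ is $\sigma$ or $\alpha\sigma$, and the first case applies with $\sigma$ in place of $\rho$.

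In either case Theorem \ref{recog} gives a Q-system of dimension $(5+\sqrt{17})/2$ in $\D'_1$. The only finite depth standard invariants at this index are those of $AH$ and its dual \cite{JMS}. Their even parts have global dimension $136+32\sqrt{17}=4(1+d^2)$, which is that of $\D_1'$. So the Q-system generates $\D_1'$.
\end{proof}

The subfactors $AH+1$ and $AH+2$ share an even part with $AH$ \cite{AG,G}. Together with Section 4, this proves Theorem \ref{A} and the ``if'' part of Theorem \ref{B}. Note that $2AH_1$, Theorem \ref{first} and Lemma \ref{out} supply the input to \cite[Section 5]{G}.

\subsection{The remaining cases}

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{B}]
Let $\M_1$ be an invertible $\D_n$-$\E$ bimodule category, and let $\kappa\bar\kappa$ be an irreducible Q-system of dimension $\theta+k$ in $\E$. Let $\M_2$ be the $\D_n$-module category of right $\kappa\bar\kappa$-modules in $\M_1$. Write $V_i$ and $\Xi_i$ for the data attached to $\M_i$ in Section 4.3.

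Right multiplication by $\kappa$ gives a nonnegative $2\times2$ matrix $J:V_1\to V_2$ with $J\Xi_1=\Xi_2J$. Its entry for the orbits $O,O'$ is
\[(|O||O'|)^{-1/2}\sum_{\mu\in O,\ \mu'\in O'}(\mu\kappa,\mu').\]
The sum is divisible by $|O|$ and by $|O'|$. So \emph{the square of each entry of $J$ is an integer}.

The operator $J^TJ$ is rational in the basis of orbit sums and commutes with $\Xi_1$, so it lies in $\Q[\Xi_1]$. Its Perron--Frobenius eigenvalue is $\theta+k$. Arguing in the same way for $JJ^T$, we get
\[J^TJ=\tfrac12(1+\Xi_1)+k,\qquad JJ^T=\tfrac12(1+\Xi_2)+k .\]
The diagonal entries are integers, so $a$ is odd for both module categories. By Lemma \ref{a}, after ordering the orbits, each of these two matrices is
\[P_1=\begin{pmatrix}1+k&\sqrt{2n}\\ \sqrt{2n}&4n+k\end{pmatrix}\qquad\text{or}\qquad P_2=\begin{pmatrix}2n+1+k&2n\\2n&2n+k\end{pmatrix},\]
corresponding to $a=1$ and $a=4n+1$.

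\smallskip\noindent\emph{Case 1: both are $P_2$.} Then $J_{12}=J_{21}$, $J_{11}^2=J_{22}^2+1$, and $J_{12}(J_{11}+J_{22})=2n$. Squaring the last equation shows that $J_{22}^2(J_{22}^2+1)$ is a perfect square. So $J_{22}=0$, $J_{12}=2n$, and $k=4n^2-2n$.

Consider any simple object $Y$ of the bimodule category containing $\kappa$, with its matrix $J_Y$. The number $d(Y)^2$ and its Galois conjugate are the eigenvalues of $J_Y^TJ_Y$, so the conjugate is nonnegative. Conjugating the identity $\sum_Yd(Y)^2=4n(1+d^2)$ of (F3) gives
\[k<\theta'+k\le4n(1+d^{-2})<4n+1 .\]
Hence $n=1$ and $k=2$.

\smallskip
In the other cases we may assume $J^TJ=P_1$, replacing $\kappa$ by $\bar\kappa$ if necessary.

\smallskip\noindent\emph{Case 2: $J^TJ=P_1$ and $k\ge1$.} Suppose both entries of the first column of $J$ are nonzero. Then both are at least $1$, and the inner product of the two columns is at least $\sqrt{4n+k}>\sqrt{2n}$, which is false. So some row of $J$ is $\big(\sqrt{1+k},\sqrt{2n/(1+k)}\big)$. Its squared norm is a diagonal entry of $P_1$ or $P_2$ lying strictly between $1+k$ and $2n+1+k$, so it equals $2n+k$. This gives $k(2n-1)=1$, so $n=k=1$.

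\smallskip\noindent\emph{Case 3: $J^TJ=P_1$ and $k=0$.} The category $\M_1$ has a simple object with $a=1$. By (F2) and Lemma \ref{dual}, there are a category $\F$ of type $n$ and an invertible $\F$-$\E$ bimodule category containing an object $\iota$ with $\iota\bar\iota=1+\xi$ and $\xi\in\mathcal X$. We work in this bimodule category, with the notation of Lemma \ref{iota}.

Write $\kappa\bar\kappa=1+\rho$. Since $d(\rho)=\theta-1$ is irrational, $\iota\rho$ contains some $\kappa_j$, and comparing dimensions gives $\iota\rho=\kappa_j$. In particular $\rho$ is simple. Let $\chi$ be the sign character of the action of $\Gamma$ on $\{\kappa_1,\kappa_2\}$, and put $w=\sum_\gamma\chi(\gamma)\gamma\iota\in V^\perp$. Then $w\rho=\pm2n(\kappa_1-\kappa_2)$, so
\[(w\rho,w)=0,\qquad\|w\rho\|^2=2n\|w\|^2 .\]
Right multiplication by $\rho$ is a self-adjoint operator on $V^\perp$, and $1+\rho=\kappa\bar\kappa$ is positive semidefinite. If $\Lambda$ is the largest eigenvalue of $\rho$ on $V^\perp$, then
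\[0\le\big(w(1+\rho)(\Lambda-\rho),w\big)=(\Lambda-2n)\|w\|^2 .\]
Let $y\in V^\perp$ be a unit eigenvector for $\Lambda$. By Frobenius reciprocity and \eqref{iso},
\[1+\Lambda^2\le\sum_{Y\in\mathrm{Irr}\,\E}(yY,y)^2=(\bar yy,\bar yy)=(y\bar y,y\bar y)=\sum_{X\in\mathrm{Irr}\,\F}(Xy,y)^2\le8n .\]
Thus $1+4n^2\le8n$, and $n=1$.
\end{proof}

The three cases correspond to $AH+2$, $AH+1$ and $AH$, in that order.

\appendix
\section{Galois conjugates of the finite quantum dilogarithm}

We keep the notation of Section 3.

\begin{theorem}\label{unit}
Let $\sigma$ be an automorphism of $\overline\Q$ with $\sigma(d)\ne d$. Then $|\sigma E(u)|=1$ for every $u\ne0$.
\end{theorem}

The proof imitates the use of Kronecker's congruence in complex multiplication. Arguments of a similar kind at the prime $2$ appear in \cite{RW,GSY}. The degree count below resembles Bir\'o's treatment of Cohn's problem \cite{Bi}.

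Let $\ell$ be an odd prime and let $\mathsf v$ be a valuation on $\overline\Q$ with $\mathsf v(\ell)=1$. We write $x\equiv y$ if $\mathsf v(x/y-1)>0$.

\begin{lemma}\label{per}
Let $E_1$ be the function attached in Section 2.3 to a pair $(L_1,\eps_1)$, with group $G_1$ of order $N_1$. Suppose that the $\ell$-part of $G_1$ is $\Z_{\ell^{j-1}}\times\Z_{\ell^{j+1}}$ with $1\le j<\ell$. Let $Z$ be the subgroup of order $\ell$ in the second factor, and suppose $\mathsf v(E_1(h))=0$ for $h\in Z$. Then $E_1(u+h)\equiv E_1(u)$ for all $u\in G_1$ and $h\in Z$.
\end{lemma}

\begin{proof}
Call a function integral if all its values have valuation at least $0$, and normalize Fourier transforms by $N_1^{-1/2}$. We first prove:
\begin{itemize}
\item[$(*)$] If $\phi$ and $\hat\phi$ are integral, then the sum of $\phi$ over any coset of $Z$ has positive valuation.
\end{itemize}
Let $\zeta$ be a primitive root of unity of order $\ell^{j+1}$. For $y\in\Z_{\ell^{j+1}}$ put
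\[t(y)=\prod_{i=1}^{\ell^j-1}\frac{\zeta^y-\zeta^i}{1-\zeta^i}.\]
Up to a unit this is a Gaussian binomial coefficient. So it is integral, and it reduces to $\binom{y-1}{\ell^j-1}$. By Lucas's theorem this reduction is the indicator function of $Z$. The denominator of $t$ has valuation $j/\ell$.

Extend $t$ by zero to $G_1$. It is then a linear combination of characters with coefficients of valuation at least $-(j-1)-j/\ell>-j$. Since $\mathsf v(N_1^{1/2})=j$, the sum $\sum_u\phi(u)t(u)$ has positive valuation. This proves $(*)$ for $Z$, and translation gives the other cosets.

We have $E_1E_1^*\equiv1$ everywhere; at $0$ this holds because $\eps_1-1=\sqrt{N_1\eps_1}$. Let $\Omega$ be the maximum of $\mathsf v(E_1(u))-\mathsf v(E_1(u+h))$ over $u\in G_1$ and $h\in Z$, and choose $c$ with $\mathsf v(c)=\Omega$. For $0\ne h\in Z$, the function $\phi(u)=cE_1(u)E_1^*(u+h)$ is integral. By \eqref{pent} and the hypothesis on $E_1(h)$, so is $\hat\phi$.

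Take a coset of $Z$ on which $\Omega$ is attained, and identify it with $\mathbb F_\ell$. Choose $c_1$ whose valuation is the minimum of $\mathsf v(E_1)$ on this coset. There $E_1/c_1$ and $cc_1E_1^*$ are integral, and their reductions $f$ and $g$ are nonzero. The product $fg$ is constant. We have $\sum_xf(x)g(x+h)=0$ for all $h$: for $h\neq0$ this is $(*)$, and for $h=0$ it holds because $fg$ is constant.

View $f$ and $g$ as polynomials of degrees $r,s\le\ell-1$. If $r+s\ge\ell-1$, then some iterated difference $g_1$ of $g$ has degree $\ell-1-r$, and $\sum_xf(x)g_1(x)\ne0$. This is a contradiction. So $r+s<\ell-1$, and $fg$ is constant as a polynomial. Hence $f$ and $g$ are nonzero constants, which forces $\Omega=0$. The argument therefore applies to every coset.
\end{proof}

\begin{lemma}\label{frob}
Let $\ell>\eps$ be a prime which is inert in $\Q(d)$ and does not divide $2m(m^2+4)$. Then $X(\ell u)^2\equiv X(u)^{2\ell^2}$ for $0\ne u\in G$.
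\end{lemma}

\begin{proof}
We have $\Z[d]/\ell\cong\mathbb F_{\ell^2}$, and $\eps^{(\ell+1)/2}=d^{\ell+1}=-1$ in this field. So the order $r$ of $\eps$ modulo $\ell$ is even and divides $\ell+1$, and $\eps^{r/2}=-1$ modulo $\ell$. As $\eps$ has norm $1$, the only scalars among its powers are $\pm1$. Hence $\eps$ permutes the $\ell+1$ lattices $L\subsetneq L_1\subsetneq\ell^{-1}L$ in orbits of size $r/2$.

We check the hypotheses of Lemma \ref{per} for $(L_1,\eps^r)$, identifying $G_1$ with $(1-\eps^r)^{-1}L_1/L_1$. Write $\eps^r-1=\ell^j\eta$ with $\eta$ an $\ell$-adic unit. Then $\ell^{2j}\le N_1<\eps^r<\ell^{\ell+1}$, so $1\le j<\ell$. Since $\eps^r$ has norm $1$, the trace of $\eta$ is divisible by $\ell$. So $\eta$ is not a scalar modulo $\ell$, and it moves every line of $\ell^{-1}L/L$. Thus, $\ell$-adically, $\ell^{-1}L$ has a basis $e_1,e_2$ with
\[L_1=\langle e_1,\ell e_2\rangle,\qquad\eta^{-1}L_1=\langle\ell e_1,e_2\rangle .\]
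It follows that the $\ell$-part of $G_1$ is $\Z_{\ell^{j-1}}\times\Z_{\ell^{j+1}}$, and that $Z=\ell^{-1}L/L_1$. The unit $\eps^{r/2}$ preserves $L_1$ and acts by $-1$ on $Z$. By Lemma \ref{s}, $s_{L_1}$ vanishes on $Z\setminus\{0\}$, so $E_1$ is a root of unity there. Also $E_1(0)$ is a unit. Thus Lemma \ref{per} applies.

Put $x=u/(1-\eps)$, so that $x\notin\ell^{-1}L$. Lemma \ref{s} gives
\[s_L(\ell x)=\sum_{y\in Z}s_{L_1}(x+y),\qquad\sum_{L_1}s_{L_1}(x)=\ell s_L(x)+s_L(\ell x),\]
and also $s_{\eps L_1}(x)=s_{L_1}(x)$. By Lemma \ref{per}, $\eps^{rs_{L_1}(x+y)}\equiv\eps^{rs_{L_1}(x)}$ for $y\in Z$. The first identity then yields
\[X(\ell u)^r\equiv\eps^{r\ell s_{L_1}(x)}.\]
Multiply these congruences over representatives of the $2(\ell+1)/r$ orbits. By the second identity the result is
\[X(\ell u)^{2(\ell+1)}\equiv X(u)^{2\ell^2}X(\ell u)^{2\ell}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{unit}]
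Put $W=X^2$. Let $F$ be a finite Galois extension of $\Q$ containing $d$, the values of $W$, and the $m$th roots of unity. Let $\sigma$ raise these roots of unity to the power $t$.

By Chebotarev's theorem, $\sigma|_F$ is a Frobenius element at primes above infinitely many $\ell$. These $\ell$ are inert in $\Q(d)$ and congruent to $t$ modulo $m$. For all large such $\ell$, Lemma \ref{frob} gives
\[\sigma^2W(u)\equiv W(u)^{\ell^2}\equiv W(tu).\]
A nonzero algebraic number has positive valuation at only finitely many primes, so $\sigma^2W(u)=W(tu)$.

Apply this to $\sigma c$ as well, where $c$ is complex conjugation. Since $W$ is real, we obtain
\[\sigma c\sigma W(u)=W(-tu)=\sigma^2W(-u).\]
Hence $\overline{\sigma W(u)}=\sigma W(-u)=\sigma W(u)^{-1}$. Finally $E(u)^4=W(u)\q(u)^{-2}$, so $|\sigma E(u)|=1$.
\end{proof}

\end{document}
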